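\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{notation}{Notation}

\def\tr{\mathrm{tr}}
\def\pf{\noindent{\bf Proof:} }
\def\QED{\hfill{\bf Q.E.D.}\medskip}
\def\cH{\mathcal{H}}
\def\cS{\mathcal{S}}
\def\cR{\mathcal{R}}
\def\cC{\mathcal{C}}
\def\cL{\mathcal{L}}
\def\cX{\mathcal{X}}

\begin{document}

\title{\bf Block Decomposition of SU$(2^n)$, Asymptotically Optimal Gate Counts and the Minimum Control Time of Spin Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every unitary transformation on $n$ qubits can be built exactly from one qubit gates and $(\frac14+o(1))4^n$ CNOT gates, or from $(\frac19+o(1))4^n$ general two qubit gates. The circuits use no ancillas and couple only neighbours on a chain. Both constants match the lower bounds given by counting parameters. We also obtain the optimal constants for state preparation and for all isometries. The construction rests on a block decomposition in which nearly all parameters lie in factors close to the identity. With fast local pulses, the same decomposition shows that the worst case time needed to steer $n$ coupled spins is $4^n2^{-\Theta(\sqrt n)}$ on a chain and $4^n2^{-\Theta(\sqrt{n\log n})}$ when all pairs are coupled.
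\end{abstract}

\section{Introduction}

One and two qubit gates suffice for any quantum computation \cite{barenco}, and a basic question is how many of them a general transformation needs. Khaneja and Glaser \cite{KG} constructed every element of $SU(2^n)$ on a chain of coupled spins by repeated Cartan decomposition. Recursions of this kind still give the best published counts for general $n$. The quantum Shannon decomposition \cite{QSD} uses about $\frac{23}{48}4^n$ CNOT gates, the block-ZXZ method \cite{krol} about $\frac{22}{48}4^n$, and the recent method of Kang and Oh \cite{kang} about $\frac{85}{192}4^n$. These counts allow gates between any two qubits. For state preparation, the count $\frac{23}{24}2^n$ for even $n$ \cite{plesch} has been lowered in \cite{li,kang}. The lower bounds from counting parameters are about $\frac14 4^n$ for unitaries \cite{SMB} and $\frac12 2^n$ for states \cite{plesch,iten}.

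There is evidence that the lower bound is the truth. Wierichs, Kottmann and Killoran \cite{brick} conjecture that certain brick wall circuits of minimal size are universal, and support this for $n\le5$. Dong and Fan have proved that the optimal $14$ CNOT gates suffice for three qubits (see \cite{yang}). However, the recursion $c_n\le4c_{n-1}+3\cdot2^{n-1}$ of \cite{QSD}, stopped at $j$ qubits, has leading constant $(c_j+3\cdot2^{j-1})/4^j$. This is $\frac{13}{32}$ for $c_3=14$, and it exceeds $\frac14$ for every fixed $j$.

In this paper we determine the leading constant. An isometry from $m$ to $n$ qubits has
$$\Delta=\Delta(m,n)=2^{n+m+1}-4^m$$
real parameters. Theorem \ref{th:main} shows that, for an absolute constant $c>0$, every such isometry can be realized on a chain with
$$\Bigl(\tfrac14+O(2^{-cn})\Bigr)\Delta\ \text{ CNOT gates},\quad\text{or}\quad\Bigl(\tfrac19+O(2^{-cn})\Bigr)\Delta\ \text{ two qubit gates}.$$
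Neither constant can be improved, whatever the connectivity. The proof has two parts. We first find a circuit of nearly minimal size whose Jacobian is onto, so that it covers a neighbourhood of the identity. We then show that covering such a neighbourhood on a fraction of the qubits is enough to reach every target, at the same cost per parameter.

In NMR the more natural cost is time. For a coupling graph on $n$ spins the propagator obeys, in suitable units,
\begin{equation}\label{eq:control}
\dot U=-i\Bigl(\sum_{\text{edges }\{j,l\}}Z_jZ_l+H_{\rm rf}(t)\Bigr)U,\qquad U(0)=I,
\end{equation}
where $H_{\rm rf}$ is any sum of one spin terms and instantaneous pulses are allowed. Time optimality beyond two spins was left open in \cite{KG}. A closely related quantity is the diameter of the unitary group in the infinite cliff metric of complexity geometry. After lower bounds by Brown \cite{brown} and Fang \cite{fang}, Liu and Zheng \cite{liu} showed that this diameter is $4^n2^{o(n)}$, taking their upper bound from a gate count. Theorem \ref{th:time} and Corollary \ref{cor:cliff} determine the order of the second term in the exponent. The optimal time turns out to be smaller than the optimal gate count by more than any power of $n$.

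\section{Pauli Strings, Circuits and Local Coordinates}

\begin{notation}{\rm
$X,Y,Z$ are the Pauli matrices. A {\it string} is a tensor product of $I,X,Y,Z$ other than the identity, and its {\it support} is the set of sites where it is not $I$. For a register of $k$ qubits put $q=2^k$ and $D=q^2-1$. The $D$ strings form an orthonormal basis of the space $\cH$ of traceless Hermitian matrices, with $\langle A,B\rangle=\tr(AB)/q$. We write $|\cdot|$ for Euclidean norms, $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm. Throughout, $k$ and $n$ are large and implied constants are absolute.

One qubit gates are free and global phases are ignored. A circuit on $n$ qubits {\it realizes} an isometry $V$ from $m$ qubits if it maps $|0\rangle^{\otimes(n-m)}\otimes\psi$ to $V\psi$ for all $\psi$. A {\it two level unitary} fixes all but two computational basis vectors.}
\end{notation}

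We use the following published facts.
\begin{enumerate}
\item[(F1)] A two level unitary on $n$ qubits is a product of $O(n^2)$ CNOT and one qubit gates, without ancillas \cite{barenco}. It therefore takes $O(n^3)$ gates on a chain.
\item[(F2)] The Clifford group permutes the strings transitively, up to sign. A Clifford unitary on $k$ qubits takes $O(k^2)$ gates \cite{AG}, hence $O(k^3)$ on a chain. The same bound follows for $e^{i\theta P}$, where $P$ is any string.
\item[(F3)] Every $u\in SU(4)$ takes at most three CNOT gates. Two suffice if $\tr\,\gamma(u)$ is real, where $\gamma(u)=u\,(Y\otimes Y)\,u^T(Y\otimes Y)$ \cite{SMB,SBM}.
\item[(F4)] Let $g$ be a product of $s$ independent gates, each Haar distributed in $U(4)$ and placed on a uniformly random bond of a chain of $k$ qubits. Then $\mathbb E\,(g^{\otimes4}\otimes\bar g^{\otimes4})$ is within $(1-c_0/k)^s$ of its Haar value in operator norm, for an absolute $c_0>0$ \cite{BHH}.
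\item[(F5)] In the Frobenius metric, $SU(q)$ has Ricci curvature $q/2$. By the resulting Poincar\'e inequality, a $\lambda$-Lipschitz real function has Haar variance at most $2\lambda^2/q$ \cite{AGZ}.
\end{enumerate}

We also need the inverse function theorem with an explicit radius.

\begin{lemma}\label{lem:ift}
Let $\beta\ge1$, and let $\Psi$ be a smooth map between Euclidean spaces, defined for $|x|\le1/\beta$. Suppose that $\Psi(0)=0$, that the second derivative is bounded by $\beta$, and that $d\Psi(0)$ has a right inverse $J$ of norm at most $\beta$. Then every $y$ with $|y|\le1/(4\beta^3)$ equals $\Psi(x)$ for some $|x|\le2\beta|y|$.
\end{lemma}

\pf On the ball $|z|\le2|y|$, the map $z\mapsto y+z-\Psi(Jz)$ has derivative of norm at most $2\beta^3|y|\le\frac12$, and it sends $0$ to $y$. It is therefore a contraction of this ball. Take $x=Jz$ at its fixed point. \QED

\begin{corollary}\label{cor:chart}
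Let $F$ map a ball of radius $q^{-O(1)}$ about $0\in\mathbb R^N$ into $SU(q)$, with $F(0)=I$ and with first and second derivatives bounded by $q^{O(1)}$. Suppose that the directions $A_j=-i\,\partial_jF(0)$ satisfy
\begin{equation}\label{eq:frame}
\sum_j\langle A_j,H\rangle^2\ge q^{-O(1)}|H|^2\qquad\text{for all }H\in\cH.
\end{equation}
Then there is a constant $a$, depending only on the implied exponents, such that every $e^{iH}$ with $H\in\cH$ and $\|H\|\le q^{-a}$ equals $F(\theta)$ for some $|\theta|\le1/q$.
\end{corollary}

\pf On a ball of radius $q^{-O(1)}$ we have $\|F-I\|\le1/q$. There $\Psi=-i\log F$ is traceless, because its trace lies in $2\pi\mathbb Z$ and has modulus less than $2\pi$. By (\ref{eq:frame}), $d\Psi(0)$ has a right inverse of norm $q^{O(1)}$. Apply Lemma \ref{lem:ift}. \QED

\section{The Two Qubit Case}

To meet the lower bounds, a general two qubit gate must contribute nine new parameters and a CNOT gate four. We arrange this first on one bond, near the Clifford gate
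$$S=\exp\bigl(\tfrac{i\pi}{4}(XX+YY)\bigr)\in SU(4),$$
known as iSWAP. Tensor signs are omitted in this section. The gate is symmetric in its two qubits and $S^2=ZZ$. Conjugation by $S$ gives
\begin{equation}\label{eq:move}
XI\mapsto ZY,\qquad YI\mapsto-ZX,\qquad ZI\mapsto IZ.
\end{equation}
Thus a single Pauli factor always moves to the other site, leaving $Z$ or $I$ behind.

\begin{lemma}\label{lem:gate}
For $p=8$ and $p=9$ there is a smooth map $\Gamma_p$ from a neighbourhood of $0\in\mathbb R^p$ to $SU(4)$ with $\Gamma_p(0)=S$ and $\partial_j\Gamma_p(0)=iP_jS$, where the $P_j$ are distinct strings supported on both sites. Every value of $\Gamma_8$ takes at most two CNOT gates.
\end{lemma}

\pf Put $A=\sum_j\theta_jP_j$ and $u=e^{iA}S$. For $p=9$ use all nine strings and take $\Gamma_9=u$.

For $p=8$ omit $ZZ$. Following \cite{SMB}, we correct $u$ by a $ZZ$ rotation. A string $P$ supported on both sites satisfies $(YY)P^T(YY)=P$. Hence $\gamma(u)=e^{iA}(ZZ)e^{iA}$ and
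$${\rm Im}\,\tr\,\gamma(e^{i\psi ZZ}u)=\cos2\psi\;{\rm Im}\,\tr\,\gamma(u)+\sin2\psi\;{\rm Re}\,\tr\bigl(ZZ\,\gamma(u)\bigr).$$
This vanishes for
$$\psi(\theta)=-\frac12\arctan\frac{{\rm Im}\,\tr\,\gamma(u)}{{\rm Re}\,\tr(ZZ\,\gamma(u))}.$$
The denominator is $4$ at $\theta=0$. The numerator is ${\rm Im}\,\tr(ZZ\,e^{2iA})=O(|\theta|^2)$, since $\tr(ZZ\,A)=0$. So $\psi$ is smooth near $0$, with $\psi(0)=0$ and $d\psi(0)=0$. Take $\Gamma_8=e^{i\psi ZZ}u$ and use (F3). \QED

\section{How many gates cover a neighbourhood of the identity?}

\noindent{\bf Main Idea:} We build a circuit on $k$ qubits with about $q^{1/4}$ parameters, no two of which move it in the same direction. Conjugating it by a short random circuit turns these directions into nearly fresh ones, at negligible relative cost. Such conjugates fill almost all of $\cH$, and individual rotations supply the rest.

Computing Jacobians at Clifford points is an idea of Haferkamp et al.\ \cite{haferkamp}. The spreading described by (\ref{eq:move}) is familiar from dual unitary circuits \cite{bertini}. That generic translates of a subspace fill an irreducible representation with little waste is known in the theory of secant varieties \cite{BC}. Here the translates must also be cheap and well conditioned.

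\subsection{A long circuit with distinct directions}

Fix $p\in\{8,9\}$. A {\it sweep} applies gates to the bonds $\{1,2\},\dots,\{k-1,k\}$ in this order. Each gate consists of a one qubit Clifford gate on each of its two sites, followed by a copy of $\Gamma_p$ with its own parameters. Let $\cC(\theta)$ consist of $\lfloor q^{1/4}/(9k)\rfloor$ sweeps. Its number $\ell$ of parameters satisfies $\frac12q^{1/4}\le\ell\le q^{1/4}$. The unitary $\cC(0)$ is Clifford, and each direction $-i\,\partial_j\cC(0)\,\cC(0)^{-1}$ is a string up to sign.

\begin{lemma}\label{lem:seed}
The one qubit Clifford gates can be chosen so that these $\ell$ strings are distinct.
\end{lemma}

\pf Choose the Clifford gates independently and uniformly, and set $\theta=0$. Directions belonging to the same gate are distinct. Write $(u,j)$ for the gate on bond $\{j,j+1\}$ in sweep $u$. Consider a direction $P$ at one gate, which we label $(0,i)$ by shifting the sweep index, and a direction $P'$ at a later gate $(u,j)$. Let $Q$ be the result of conjugating $P$ by all gates after $(0,i)$, up to and including $(u,j)$. The two directions give the same string exactly when $Q=\pm P'$.

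Call $(0,i+1),\dots,(0,k-1)$ and $(1,i-1),(2,i-2),\dots,(i-1,1)$ the {\it front gates}. There are $k-2$ of them. Before sweep $v\ge1$, the evolving string has no support to the left of site $i-v+1$. Hence the gates $(v,j')$ with $j'<i-v$ do not affect it and can be dropped. Any remaining gate of sweep $v$ that is not a front gate acts on sites $\ge i-v+1$, so it commutes with the front gates of later sweeps. We may therefore apply the front gates first.

By (\ref{eq:move}), each front gate receives exactly one factor different from $I$, moves it outward, and leaves $I$ or $Z$ on a site that no later front gate touches. Conditionally on the earlier front gates, these two outcomes have probabilities $\frac13$ and $\frac23$. There are four cases.
\begin{enumerate}
\item If $j<i-u$, the support of $Q$ misses the bond of $P'$.
\item If $j=i-u$, then $u\ge1$ and $k>j+1$. After the front gates, the support contains site $k$. The other gates act only on sites $>j+1$, so $Q$ still has support among those sites.
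\item If $j>i-u$ and $u<i$, the support of $Q$ contains site $i-u$, which is outside the bond of $P'$.
\item If $u\ge i$, all $k-2$ front gates have acted. Their output equals any given string, up to sign, with probability at most $(2/3)^{k-2}$. The remaining gates are independent of them and permute the strings up to sign.
\end{enumerate}
So $Q=\pm P'$ is impossible in the first three cases and has probability at most $(2/3)^{k-2}$ in the last. A union bound finishes the proof, since $\ell^2(2/3)^{k-2}\le\frac94(2\sqrt2/3)^k<1$. \QED

\subsection{Filling the Lie algebra by conjugation}

Let $\cS$ be the set of $\ell$ strings given by Lemma \ref{lem:seed}.

\begin{lemma}\label{lem:moment}
There is a distribution $\mu$ on chain circuits of $O(k^2)$ gates with the following property. Let $M$ be a symmetric operator on $\cH$ with $0\le M\le I$, and put $\tau=\tr M/D$. Then the $\ell\times\ell$ matrix with entries $B_{PQ}=\langle gPg^\dagger,M(gQg^\dagger)\rangle$, for $P,Q\in\cS$, satisfies
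$$\mathbb E_{g\sim\mu}\|B-\tau I\|_F^2\le33\,\ell^2/q^2.$$
\end{lemma}

\pf An entry of $B-\tau I$ is $f(g)=\langle gPg^\dagger,(M-\tau I)(gQg^\dagger)\rangle$. Its Haar mean is zero by Schur's lemma, because the adjoint representation is irreducible. Since $|gPg^\dagger-hPh^\dagger|\le2\|g-h\|_F/\sqrt q$, the function $f$ is $4/\sqrt q$-Lipschitz. By (F5), the Haar mean of $f^2$ is at most $32/q^2$.

Expanding $M$ in the basis of strings writes $f^2$ as a linear combination of entries of $g^{\otimes4}\otimes\bar g^{\otimes4}$. The absolute values of the coefficients sum to $q^{O(1)}$, uniformly in $M$. Using (F4) with a suitable $s=O(k^2)$ therefore changes the mean of $f^2$ by at most $q^{-2}$. Sum over the entries. \QED

\begin{lemma}\label{lem:fill}
Put $\epsilon=q^{-1/4}$ and $t=\lfloor D/(\ell(1-4\epsilon))\rfloor$. There are chain circuits $g_1,\dots,g_t$ of $O(k^2)$ gates, and a set $\cR$ of at most $2\epsilon D$ strings, such that the matrices $g_jPg_j^\dagger$ $(j\le t,\ P\in\cS)$ together with $\cR$ satisfy (\ref{eq:frame}).
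\end{lemma}

\pf We use the leave-one-out resolvent argument of random matrix theory \cite{MP}. Let $E_j:\mathbb R^\ell\to\cH$ be the isometry with columns $g_jPg_j^\dagger$. Put
$$\sigma=\epsilon^2,\qquad G=\sum_{j\le t}E_jE_j^T,\qquad M=\sigma(\sigma I+G)^{-1}.$$
We claim that $\tr M<\epsilon D$ for some $g_1,\dots,g_t$ in the support of $\mu$.

Suppose not. Draw $g_1,\dots,g_{t+1}$ independently from $\mu$, and condition on the first $t$. Then $\tau\ge\epsilon$. By Lemma \ref{lem:moment} and Markov's inequality, $B=E_{t+1}^TME_{t+1}$ satisfies $B\ge\frac\epsilon2I$ except with probability $132\,\ell^2/(\epsilon q)^2\le132/q\le\epsilon$. Put $A=\sigma I+\sum_{j\le t+1}E_jE_j^T$. The Woodbury identity gives
$$E_{t+1}^TA^{-1}E_{t+1}=B(\sigma I+B)^{-1}.$$
This matrix is positive semidefinite, and it is at least $(1-2\epsilon)I$ when $B\ge\frac\epsilon2I$. Its expected trace is thus at least $\ell(1-3\epsilon)$. By symmetry among the $t+1$ samples,
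$$(t+1)\ell(1-3\epsilon)\le\mathbb E\,\tr\bigl((A-\sigma I)A^{-1}\bigr)\le D.$$
This contradicts the choice of $t$ and proves the claim.

Fix such $g_j$. Let $\mathcal N$ be the span of the eigenvectors of $G$ with eigenvalue at most $\sigma$. Since $M\ge\frac12I$ on $\mathcal N$, we have $d=\dim\mathcal N\le2\epsilon D$. Write a basis of $\mathcal N$ as a $D\times d$ matrix with rows indexed by strings. Let $\cR$ index a $d\times d$ minor of largest absolute value. By Cramer's rule, every row is a combination of the rows in $\cR$ with coefficients of modulus at most $1$. So $|v|\le D|v_{\cR}|$ for $v\in\mathcal N$, where the subscript denotes projection onto the span of $\cR$.

Now write $H=v+w$ with $v\in\mathcal N$ and $w\perp\mathcal N$. Then $\sigma|w|^2\le\langle H,GH\rangle$, and
$$|H|\le|w|+D\bigl(|H_{\cR}|+|w|\bigr)\le(D+1)\sigma^{-1/2}\langle H,GH\rangle^{1/2}+D|H_{\cR}|.$$
The left side of (\ref{eq:frame}) equals $\langle H,GH\rangle+|H_{\cR}|^2$, so (\ref{eq:frame}) follows. \QED

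\begin{notation}{\rm Put $\kappa=\frac14$ when CNOT gates are counted, and $\kappa=\frac19$ when general two qubit gates are counted.}
\end{notation}

\begin{theorem}\label{th:local}
There is a constant $a$ such that every $e^{iH}$ with $H\in\cH$ and $\|H\|\le q^{-a}$ can be built on a chain of $k$ qubits with $\kappa q^2+O(k^3q^{7/4})$ gates.
\end{theorem}

\pf Take $p=8$ for CNOT gates and $p=9$ otherwise. By Lemma \ref{lem:fill}, the map
$$F(\theta)=\prod_{j=1}^t\Bigl(g_j\,\cC(\theta^{(j)})\,\cC(0)^{-1}g_j^\dagger\Bigr)\prod_{P\in\cR}e^{i\theta_PP}$$
satisfies (\ref{eq:frame}). It has $O(q^2)$ variable unitary factors, each with bounded first and second derivatives in operator norm. So Corollary \ref{cor:chart} applies.

The copies of $\Gamma_p$ cost $\kappa$ gates per parameter, for a total of $\kappa t\ell\le\kappa D/(1-4\epsilon)$. There are $O(t+|\cR|)=O(q^{7/4})$ other factors, and each costs $O(k^3)$ gates by (F2) and (F3). \QED

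\section{How do small blocks generate $SU(2^n)$?}

\noindent{\bf Main Idea:} Elimination by Givens rotations is one of the oldest synthesis methods \cite{reck,barenco}. We perform it on $q\times q$ blocks. Once a few well chosen blocks of a column have been merged into the pivot, every other block is small compared with it. Removing such a block is a short motion in the symmetric space $SU(2q)/S(U(q)\times U(q))$, the space that underlies \cite{KG}. We produce this motion, which has $2q^2$ parameters, from two $k$ qubit unitaries near the identity. They are applied without controls. They therefore act on every other block row as well, but this does not disturb the zeros already created.

\begin{definition}{\rm {\bf(Small block)} Write $\mathbb C^{2^n}=\mathbb C^K\otimes\mathbb C^q$, where the second factor consists of the last $k$ qubits. Fix an integer constant $a\ge2$. A {\it small block} is a unitary $I\otimes e^{iH}$ with $H\in\cH$ and $\|H\|\le q^{-a}$. For $0\le x<K$, {\it row $x$} is the subspace $|x\rangle\otimes\mathbb C^q$. Put $b=a+2$.}
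\end{definition}

\begin{lemma}\label{lem:step}
Let $x\ne y$, and let $\Phi$ be a $q\times q$ matrix with $\|\Phi\|_F\le q^{-b}$. There is a product $W$ of two small blocks and $4q$ two level unitaries which preserves every row other than $x$ and $y$, and whose blocks satisfy $W_{yx}+W_{yy}\Phi=0$.
\end{lemma}

\pf Let $\pi_1$ and $\pi_2$ be the projections onto $(|x\rangle+|y\rangle)/\sqrt2$ and $(|x\rangle+i|y\rangle)/\sqrt2$. For a diagonal unitary $E$ on $\mathbb C^q$ put
$$\Lambda_j(E)=\pi_j\otimes E+(I-\pi_j)\otimes I.$$
This is a product of $q$ two level unitaries. Let $\Xi={\rm diag}(1,\omega,\dots,\omega^{q-1})$ with $\omega=e^{2\pi i/q}$. Split a Hermitian matrix as $H=H^d+H^o$, its diagonal and off-diagonal parts. For Hermitian $H_1,H_2$ define
$$W=W_2W_1,\qquad W_j=\Lambda_j(\Xi)\,(I\otimes e^{iH_j^o})\,\Lambda_j(\Xi^\dagger e^{iH_j^d}).$$
On each row other than $x$ and $y$, $W$ acts as $e^{iH_2^o}e^{iH_1^o}$. To first order,
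$$W=I+i\sum_{j=1}^2\bigl(I\otimes H_j^o+\pi_j\otimes\cL H_j\bigr),\qquad \cL H=\Xi H^o\Xi^\dagger-H^o+H^d.$$
The map $\cL$ fixes diagonal entries and multiplies the off-diagonal entry $(r,s)$ by $\omega^{r-s}-1$, whose modulus is at least $4/q$. It is thus a bijection of the Hermitian matrices, with inverse of norm $O(q)$ for $\|\cdot\|_F$.

Consider $\Psi(H_1,H_2)=-W_{yy}^{-1}W_{yx}$. In Frobenius norms, it is smooth with bounded second derivative on a ball of constant radius. Also $\Psi(0)=0$ and
$$d\Psi(0)(H_1,H_2)=-\tfrac i2\bigl(\cL H_1+i\,\cL H_2\bigr).$$
This is a real linear bijection onto all complex $q\times q$ matrices, with inverse of norm $O(q)$. Since $b\ge4$, Lemma \ref{lem:ift} with $\beta=O(q)$ solves $\Psi=\Phi$ with $\|H_j\|_F=O(q^{1-b})\le q^{-a}$. Each $H_j^o$ is traceless, so $I\otimes e^{iH_j^o}$ is a small block. \QED

The pivot is chosen by a maximal volume argument, a standard device of numerical linear algebra \cite{GT}.

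\begin{lemma}\label{lem:pivot}
Let $K_0>q$. Suppose that more than $K_0$ positive semidefinite $q\times q$ matrices $G_x$ sum to $I$. Then there is a set $\cX$ of $K_0$ indices such that $G=\sum_{x\in\cX}G_x$ is invertible and $\tr(G^{-1}G_y)\le q/(K_0-q)$ for all $y\notin\cX$.
\end{lemma}

\pf Choose $\cX$ to maximize $\det G$. The maximum is positive, because some $q$ of the matrices already have trivial common kernel. Let $y\notin\cX$ and $G'=G+G_y$. Since $\sum_{x\in\cX}\tr(G'^{-1}G_x)\le q$, some $x\in\cX$ has $\tr(G'^{-1}G_x)\le q/K_0$. By maximality,
$$\det G\ge\det(G'-G_x)\ge\Bigl(1-\frac q{K_0}\Bigr)\det G'\ge\Bigl(1-\frac q{K_0}\Bigr)\bigl(1+\tr(G^{-1}G_y)\bigr)\det G.$$
Rearranging gives the bound. \QED

\begin{theorem}\label{th:global}
Let $k=\lfloor n/(2b+4)\rfloor$ and $k\le m\le n$. Every isometry from $m$ to $n$ qubits is realized by a product of at most $\Delta/q^2$ small blocks and $O(\Delta/q)$ two level unitaries.
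\end{theorem}

\pf View the isometry as a $K\times L$ array of $q\times q$ blocks, where $L=2^m/q$. Then $\Delta=(2KL-L^2)q^2\ge KLq^2$. Put $K_0=q^{2b+1}+q$. The choice of $k$ gives $K\ge qK_0$.

We multiply on the left and treat the block columns $j=0,\dots,L-1$ in turn. When column $j$ is reached, each earlier column consists of one unitary block on the diagonal. By orthogonality, the blocks $B_x$ of column $j$ vanish for $x<j$. The matrices $G_x=B_x^\dagger B_x$, $x\ge j$, sum to $I$. Choose $\cX$ by Lemma \ref{lem:pivot}, or take all rows $x\ge j$ if there are at most $K_0$ of them.

First apply ordinary Givens rotations within the rows $\cX\cup\{j\}$, so that among these rows only $B_j$ is nonzero. This takes $O(K_0q^2)$ two level unitaries and gives $B_j^\dagger B_j\ge G$.

Next take each remaining row $y>j$ in turn, and put $\Phi=B_yB_j^{-1}$ for the current blocks. Then
$$\|\Phi\|_F^2=\tr\bigl((B_j^\dagger B_j)^{-1}G_y\bigr)\le\tr(G^{-1}G_y)\le q^{-2b}.$$
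Lemma \ref{lem:step} with $x=j$ replaces $B_y$ by $(W_{yx}+W_{yy}\Phi)B_j=0$. By unitarity, $B_j^\dagger B_j$ increases by $G_y$. Every other row is multiplied by a unitary, so it keeps its matrix $G_x$ and all its zero blocks. The earlier columns vanish in rows $j$ and $y$, so they keep their form. Hence the same estimate applies at the next step.

At the end only $L$ unitary diagonal blocks remain, and $O(Lq^2)$ two level unitaries reduce them to the identity. Lemma \ref{lem:step} has been used at most
$$\sum_{j<L}(K-1-j)\le KL-\tfrac12L^2=\Delta/(2q^2)$$
times. The number of two level unitaries is $O(LK_0q^2+KLq)=O(\Delta/q)$. Inverting the product realizes the isometry. \QED

\subsection{Counting the gates}

\begin{theorem}\label{th:main}
There is a constant $c>0$ with the following property. For $0\le m\le n$, every isometry from $m$ to $n$ qubits is realized exactly, on a chain of $n$ qubits, with at most $(\kappa+O(2^{-cn}))\Delta$ gates. Almost every such isometry needs at least $\kappa(\Delta-3n-1)$ gates, even if all pairs of qubits may interact.
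\end{theorem}

\pf Take an integer $a\ge2$ for which Theorem \ref{th:local} holds, and take $k$ as in Theorem \ref{th:global}. If $m\ge k$, these two theorems and (F1) give the count
$$\frac{\Delta}{q^2}\bigl(\kappa q^2+O(k^3q^{7/4})\bigr)+O\Bigl(\frac{n^3\Delta}q\Bigr)=\bigl(\kappa+O(n^3q^{-1/4})\bigr)\Delta.$$
This has the required form, because $k=\Theta(n)$.

If $m<k$, we split the isometry $V$ as in the Schmidt method \cite{plesch}. Let $h=\lfloor n/8\rfloor\ge k$. The ranges of the maps $(\langle z|\otimes I)V$, for $z\in\{0,1\}^h$, span a space of dimension at most $2^{h+m}$. Hence $V=(I_{2^h}\otimes V_2)V_1$, where $V_1$ is an isometry from $m$ to $2h+m$ qubits and $V_2$ is one from $h+m$ to $n-h$ qubits. Ordinary Givens rotations realize $V_1$ with $O(n^34^{3h})=O(n^32^{3n/4})$ gates, and $O(n^2)$ swaps put its outputs in place. The first case applies to $V_2$, and
$$\Delta(h+m,n-h)\le2^{n+m+1}\le(1+2^{m-n})\Delta(m,n).$$
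Since $\Delta(m,n)\ge2^n$, the upper bound follows.

The lower bound is the usual parameter count \cite{SMB,iten}. After a first layer of one qubit gates with $3n$ parameters, a two qubit gate adds at most $15-6=9$ parameters. A CNOT gate with the two one qubit gates after it adds at most $6-2=4$, because a rotation on each wire commutes with it. There are finitely many layouts of a given size, and isometries modulo phase form a manifold of dimension $\Delta-1$. Sard's theorem gives the claim. \QED

\begin{corollary}
The worst case CNOT count is $(\frac14+o(1))4^n$ for unitaries and $(\frac12+o(1))2^n$ for states. The worst case counts of general two qubit gates are $(\frac19+o(1))4^n$ and $(\frac29+o(1))2^n$.
\end{corollary}

\pf Take $m=n$ and $m=0$. \QED

\section{How long does an arbitrary propagator take?}

Let $T(U)$ be the infimum of the times in which the system (\ref{eq:control}) reaches $U$, and let $T_n=\sup_UT(U)$.

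A rotation $e^{i\theta P}$, with $P$ supported on one edge, takes time at most $|\theta|$. To see this, divide the time equally among all subsets of the other spins, and conjugate the free evolution by $X$ on each subset in turn. The couplings commute, so all except the chosen one cancel exactly. Local pulses then change $ZZ$ into $\pm P$. In particular, a CNOT gate takes time $O(1)$.

Small rotations about longer strings are also fast. The next lemma uses a four pulse identity of the kind given by Clinton, Bausch and Cubitt \cite{clinton}, who obtained this fractional power scaling.

\begin{lemma}\label{lem:pulse}
Let $r$ be a power of two, and let the support of the string $P$ be the vertex set of a path with $r$ edges. For $|\theta|\le\pi/4$, $e^{i\theta P}$ is a product of $r^2$ edge rotations, each of angle at most $4|\theta|^{1/r}$.
\end{lemma}

\pf Allow strings to carry signs, so that $\theta\ge0$. If $r>1$, write $P=-iAB$, where $A$ and $B$ are supported exactly on the two halves of the path and anticommute at the middle vertex. Define $\alpha,\beta\in[0,\pi/4]$ by $\tan2\alpha=\sin2\beta=\sqrt{\sin2\theta}$. Then $\cos2\beta=\cos\theta-\sin\theta$ and $\cos2\alpha=(\cos\theta+\sin\theta)^{-1}$. Both $e^{i\beta B}e^{i\beta A}$ and $e^{i\alpha A}e^{i\theta P}e^{i\alpha B}$ now expand to
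$$\cos^2\!\beta\;I+\tfrac i2\sin2\beta\,(A+B)+i\sin^2\!\beta\;P.$$
Therefore $e^{i\theta P}=e^{-i\alpha A}e^{i\beta B}e^{i\beta A}e^{-i\alpha B}$, with $\alpha,\beta\le2\sqrt\theta$. Repeat this splitting $\log_2r$ times. \QED

\begin{theorem}\label{th:time}
For the chain, $T_n=4^n2^{-\Theta(\sqrt n)}$. For the complete graph, $T_n=4^n2^{-\Theta(\sqrt{n\log n})}$.
\end{theorem}

\pf Let $r$ be a power of two within a factor two of $\sqrt n$ for the chain, and of $\sqrt{n/\log n}$ for the complete graph.

\smallskip\noindent{\it Upper bound.} The product $\prod_Pe^{i\theta_PP}$ over all strings on $k$ qubits satisfies the hypotheses of Corollary \ref{cor:chart}, with exponents that do not depend on the order of the factors. Fix an integer $a\ge2$ for which its conclusion holds, and take $k=\Theta(n)$ as in Theorem \ref{th:global}. Then every small block is such a product, in any prescribed order, with all $|\theta_P|\le1/q$.

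Let $\mathcal P$ be the set of strings on the last $k$ qubits whose support is the vertex set of a path with $r$ edges. By (F2), a uniformly random Clifford image of $\mathcal P$ contains a given string, up to sign, with probability $|\mathcal P|/D$. By a union bound, some $O(kq^2/|\mathcal P|)$ images cover all strings. Assign each string to one image and order the product image by image. Each group of factors is then a Clifford conjugate of a product of rotations about strings in $\mathcal P$. By Lemma \ref{lem:pulse} and (F2), a small block takes time $O(q^2r^2q^{-1/r}+k^4q^2/|\mathcal P|)$. Theorem \ref{th:global} and (F1) now give
$$T_n\le4^n\cdot O\bigl(r^2q^{-1/r}+k^4/|\mathcal P|+n^3/q\bigr).$$
Here $q^{-1/r}=2^{-\Omega(n/r)}$. For the chain, $|\mathcal P|\ge3^r$. For the complete graph, $|\mathcal P|\ge\binom k{r+1}=2^{\Omega(r\log n)}$. Both upper bounds follow.

\smallskip\noindent{\it Lower bound.} We follow the covering strategy of Liu and Zheng \cite{liu}. We use the Magnus series in place of their Dyson series, so that only connected supports appear.

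In the frame rotating with $H_{\rm rf}$, a propagator is a layer of one qubit gates times the propagator of a Hamiltonian $H(t)$. This Hamiltonian is a sum of edge terms, and $\|H(t)\|\le n^2$. Put $s=2^{-3n/r}/4$ and $N=\lfloor n^2T_n/s\rfloor+1$. Every unitary is then reached in $N$ intervals, on each of which $\int\|H\|\,dt\le s$.

On one interval, replace $H$ by $zH$ with complex $|z|\le1/(2s)$. The propagator stays within $e^{1/2}-1$ of $I$, so its logarithm $\sum_{j\ge1}z^jM_j$ is analytic and has norm at most $2$. Cauchy's estimate gives $\|M_j\|\le2(2s)^j$. Hence
$$\Bigl\|\sum_{j\le r}M_j\Bigr\|\le2,\qquad\Bigl\|\sum_{j>r}M_j\Bigr\|\le8^{-n}.$$
By Magnus's theorem \cite{magnus}, $M_j$ is a real combination of integrals of nested commutators of $j$ values of $-iH(t)$. So $i\sum_{j\le r}M_j$ lies in the real span of the strings supported within connected sets of at most $r+1$ sites. The dimension $\nu$ of this span is at most $n4^{r+1}$ for the chain, and at most $(4n)^{r+1}$ for the complete graph.

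The ball of radius $2$ in this span has an $8^{-n}$-net of at most $(5\cdot8^n)^\nu$ points. The one qubit layer and the global phase have a $\frac1{100}$-net of $2^{O(n\log n)}$ points. Suppose $N\le4^n$. Errors add under multiplication of unitaries, so $U(2^n)$ is covered by $2^{O(n\nu N+n\log n)}$ balls of radius $2^{1-n}+\frac1{100}<\frac1{24}$.

On the other hand, by comparing volumes, the skew-Hermitian matrices of norm at most $\frac12$ contain $2^{4^n}$ points at mutual distance at least $\frac14$. On this ball, $\|e^A-e^B\|\ge(2-e^{1/2})\|A-B\|\ge\frac13\|A-B\|$. Thus $U(2^n)$ contains $2^{4^n}$ points at mutual distance at least $\frac1{12}$. It follows that $N=\Omega(4^n/(n\nu))$, which also holds if $N>4^n$. Therefore
$$T_n\ge(N-1)s/n^2=\Omega\bigl(4^n\,2^{-3n/r}/(n^3\nu)\bigr).$$
Our choices of $r$ give both lower bounds. \QED

In the {\it infinite cliff metric}, a path is driven by Hamiltonians $H=\sum h_PP$ whose terms act on at most two qubits, and its speed is $(\sum h_P^2)^{1/2}$ \cite{liu}.

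\begin{corollary}\label{cor:cliff}
The infinite cliff diameter of $U(2^n)$ is $4^n2^{-\Theta(\sqrt{n\log n})}$.
\end{corollary}

\pf An edge rotation has length at most its angle. A one or two qubit gate, or a global phase, has length $O(1)$. So the upper bound for the complete graph carries over. A path of unit speed has $\|H\|\le4n\le n^2$ by the Cauchy--Schwarz inequality, so the lower bound carries over as well. \QED

\section{Conclusions and Future Work}

Counting parameters gives the correct leading term for the exact synthesis of unitaries, states and isometries, and a chain attains it. Control time behaves differently. It is superpolynomially smaller than the gate count, and the saving depends on the coupling graph. Both upper bounds come from Theorem \ref{th:global}, which reduces synthesis on the whole group to synthesis near the identity.

The results are asymptotic. The constant $c$ is small, and we claim no improvement over existing circuits for a few qubits. The auxiliary circuits in Lemmas \ref{lem:seed} and \ref{lem:fill} do not depend on the target, but they are obtained by probabilistic arguments, and explicit choices would be useful. It remains open whether exactly $\lceil(4^n-3n-1)/4\rceil$ CNOT gates suffice for every $n$. For Ising gates with adjustable angles, each of which can add five parameters, the leading constant is now confined to the interval $[\frac15,\frac14]$. The constants in the exponents of Theorem \ref{th:time} are also still to be found.

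\end{document}
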